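\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{{\bf P}}
\newcommand{\IP}{\{{\bf I-P}\}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sn}{\mathsf n}
\newcommand{\sj}{\mathsf j}
\newcommand{\sT}{\mathsf T}
\newcommand{\tu}{\tilde u}
\newcommand{\dle}{\mathrel{\dot\leq}}

\begin{document}

\title[Large waves in the VMB system]{Large electromagnetic waves in the Vlasov-Maxwell-Boltzmann system: global solutions, collisional heating and the lifespan of the Vlasov-Poisson-Boltzmann limit}
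\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the two-species Vlasov-Maxwell-Boltzmann system of hard spheres on the torus, we construct global classical solutions whose transverse electromagnetic field is arbitrarily large, up to a small multiple of the light speed $c$. The particles start near a Maxwellian. We describe these solutions uniformly in time: the waves are absorbed according to the classical law of collisional absorption, and they heat the plasma by a factor which can be of order $c^2$. It follows that the Vlasov-Poisson-Boltzmann limit is not global in time on the torus. For waves of amplitude $1\leq\varkappa\ll c$ it holds exactly on time intervals of length $o(c^2/\varkappa^2)$. The key point is to measure the distribution from a Maxwellian which oscillates with the wave and whose temperature is an unknown.
\end{abstract}

\maketitle
\tableofcontents

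\section{Introduction}

\subsection{The problem}
We consider two species of hard spheres with opposite charges in the box $\T^3=(\R/2\pi\mathbb Z)^3$, whose measure is normalized to one. All physical constants other than the light speed $c=1/\epsilon$ are equal to one. The densities $F_\pm(t,x,v)\geq0$ and the field $[E,B](t,x)$ solve the Vlasov-Maxwell-Boltzmann (VMB) system
\begin{gather}
\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+\epsilon v\times B)\cdot\nabla_vF_\pm=Q(F_\pm,F_++F_-),\label{VMB}\\
\partial_tE=c\nabla\times B-j,\quad\partial_tB=-c\nabla\times E,\quad\nabla\cdot E=\rho,\quad\nabla\cdot B=0,\label{Max}
\end{gather}
with data $[F_0,E_0,B_0]$, where $[\rho,j]=\int[1,v](F_+-F_-)dv$. The collision operator is $Q(F,G)=Q^+(F,G)-F\nu[G]$, with
\[
Q^+(F,G)=\iint_{\R^3\times\mathbb S^2}|(v-v_*)\cdot\omega|F(v')G(v_*')d\omega dv_*,\qquad\nu[G]=2\pi\int|v-v_*|G(v_*)dv_*,
\]
and $v'=v-((v-v_*)\cdot\omega)\omega$, $v_*'=v+v_*-v'$. The two masses and the mean of $B$ are conserved, and so are
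\begin{equation}\label{cons}
\sum_\pm\iint vF_\pm+\epsilon\int E\times B\qquad\text{and}\qquad\sum_\pm\iint|v|^2F_\pm+\int(|E|^2+|B|^2).
\end{equation}
Letting $c\to\infty$ formally gives the Vlasov-Poisson-Boltzmann (VPB) system
\begin{equation}\label{VPB}
\begin{gathered}
\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm E\cdot\nabla_vF_\pm=Q(F_\pm,F_++F_-),\\
\nabla\times E=0,\qquad\nabla\cdot E=\rho,\qquad\frac d{dt}\int E\,dx=-\int j\,dx.
\end{gathered}
\end{equation}

Global solutions of \eqref{VMB}, \eqref{Max} near a Maxwellian were constructed by Guo \cite{Guo} on the torus and by Strain \cite{St} in $\R^3$. See \cite{SG,DS,LYZ} for time decay, \cite{DLYZ} for soft potentials and \cite{CDL} for polynomial tails. Jiang, Lei and Zhao \cite{JLZ} obtained bounds independent of $c$ in $\R^3$ and deduced a global-in-time VPB limit. In all these works the electromagnetic perturbation is small. Large fields are allowed near the vacuum in $\R^3$, for relativistic models, in \cite{WY,Bi,CL}. There the waves disperse and the plasma is dilute.

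Without collisions, the limit $c\to\infty$ on bounded time intervals goes back to \cite{AU,De,Sc}. Han-Kwan, Nguyen and Rousset \cite{HNR} reached times polynomial in $c$ for small perturbations of stable equilibria on the torus. Smith \cite{Sm} proved a uniform-in-time limit with fields of order one for a linearized problem in $\R^3$, again by dispersion.

On the torus a wave cannot escape, while \eqref{VPB} contains no waves at all. This raises two questions. Does the solution exist globally when the waves are large? For how long is it described by \eqref{VPB}, and what describes it afterwards? Plasma physics predicts that a wave of frequency $\omega$ loses its energy to the particles at the rate $\nu\omega_p^2/\omega^2$, where $\nu$ is the collision frequency between the species and $\omega_p$ is the plasma frequency. This is collisional absorption, or inverse bremsstrahlung, cf. \cite{DO,Si,Kr}. The purpose of this paper is to answer both questions for large $c$, and to derive this law, with the heating it causes, from the nonlinear system. We know of no earlier rigorous derivation.

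\subsection{Notations}
\begin{itemize}
\item $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\mathcal M_{u,T}(v)=T^{-3/2}\mu((v-u)/\sqrt T)$. Pairs are written $g=[g_+,g_-]$, and $q=[1,-1]$.
\item $(\cdot,\cdot)$ and $\|\cdot\|$ are the $L^2$ inner product and norm, in $x$ or in phase space. A bar over a function of $x$ denotes its mean, and a hat its Fourier coefficients.
\item $\partial^\alpha_\beta=\partial_x^\alpha\partial_v^\beta$, and $g_\alpha=\partial^\alpha g$. We put $|g|_l=\|\jb v^lg\|_{L^2(\R^3)}$. The space $H^p_l$ has the norm $\|g\|_{p,l}^2=\sum_{|\alpha|+|\beta|\leq p}\|\jb v^l\partial^\alpha_\beta g\|^2$. The same notation is used with $\xi$ in place of $v$.
\item $\PP$ is the orthogonal projection onto divergence-free fields of mean zero, $E_T=\PP E$ and $E_L=E-E_T$. The wave is $U=[E_T,B]$. Its energy at frequency $c\sqrt m$ is
\[
w_m(t)=\frac12\sum_{|k|^2=m}|\hat U(t,k)|^2,\qquad m=1,2,\dots
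\]
\item We fix an integer $N\geq12$ and a number $\ell\geq\ell_0$, where $\ell_0$ is a large absolute constant, and put $M=N-4$. The positive constants $C$ (large), $\lambda$ (small) and those in $\lesssim$ and $\sim$ depend only on $N$ and $\ell$. The constants $C_R$ also depend on the parameter $R$ below.
\end{itemize}

\section{Main results and ideas}

\subsection{Main results}
We assume throughout that
\begin{equation}\label{H1}
F_{0,\pm}\geq0,\quad\iint F_{0,\pm}=1,\quad\nabla\cdot E_0=\rho|_{t=0},\quad\nabla\cdot B_0=0,\quad\overline{B_0}=0.
\end{equation}
We put
\[
\Lambda=1+\|U_0\|_{H^N},\qquad\eta=\Lambda/c,
\]
and define $u_0$ and $T_0$ by
\[
2u_0=\sum_\pm\iint vF_{0,\pm},\qquad3T_0+|u_0|^2=\frac12\sum_\pm\iint|v|^2F_{0,\pm}+\frac12\|E_{L,0}\|^2.
\]

\begin{theorem}\label{Th1}
There is $\delta>0$, and for every $R\geq1$ there is $\eta_R>0$, with the following property. Assume \eqref{H1} and
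\begin{gather}
\|F_0-[\mu,\mu]\|_{N,\ell}+|\overline{E_0}|\leq\delta,\label{H2}\\
\Lambda\leq R\left(1+\|U_0\|_{\dot H^{-1}}\right),\qquad\Lambda\leq\eta_Rc.\label{H3}
\end{gather}
Then \eqref{VMB}, \eqref{Max} has a unique global solution with
\begin{equation}\label{class}
F\in C([0,\infty);H^N_\ell)\cap L^2_{loc}([0,\infty);H^N_{\ell+1/2}),\qquad[E,B]\in C([0,\infty);H^N).
\end{equation}
It satisfies $F_\pm\geq0$ and
\begin{equation}\label{Ubd}
\|U(t)\|_{H^N}+(1+t/c^2)^2\|U(t)\|_{H^{N-4}}\leq C\Lambda.
\end{equation}
As $t\to\infty$, $[E,B]\to0$ in $H^{N-4}$ and $F_\pm\to\mathcal M_{u_\infty,T_\infty}$ in $H^{N-4}_\ell$, where
\[
u_\infty=u_0+\frac\epsilon2\overline{E_0\times B_0},\qquad3T_\infty+|u_\infty|^2=3T_0+|u_0|^2+\frac12\|U_0\|^2.
\]
\end{theorem}

To describe the solution, let $[W_m,T]$ solve
\begin{equation}\label{eff}
\frac{dW_m}{dt}=-\frac{\Gamma\sqrt T}{c^2m}W_m,\qquad3\frac{dT}{dt}=-\sum_m\frac{dW_m}{dt},\qquad\Gamma=\frac{64\sqrt\pi}3,
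\end{equation}
with $W_m(0)=w_m(0)$ and $T(0)=T_0$. This is the absorption law with $\omega^2=c^2m$, $\omega_p^2=2$ and $\nu=\Gamma\sqrt T/2$.

\begin{theorem}\label{Th2}
Under the assumptions of Theorem \ref{Th1}, for all $t\geq0$,
\begin{gather}
\sum_m|w_m(t)-W_m(t)|\leq C_R\,\eta\,T(t),\label{Th2a}\\
\left\|T(t)^{3/2}F_\pm\big(t,x,u_0+\sqrt{T(t)}\,\xi\big)-\mu(\xi)\right\|_{N,\ell}\leq C_R\,\eta+C(1+t)^{-10}.\label{Th2b}
\end{gather}
\end{theorem}

\begin{corollary}\label{Cor}
Fix $F_0$ and $E_{L,0}$ satisfying \eqref{H1}, \eqref{H2}, and fix a nonzero pair $U_*\in H^N$ of divergence-free fields of mean zero. Let $F^c$ be the solution with $U_0=\varkappa_cU_*$, where $0\leq\varkappa_c=o(c)$. Then \eqref{VPB} has a unique global solution $F^P$ in the class \eqref{class} with data $[F_0,E_{L,0}]$. For any $t_c\in(0,\infty]$, as $c\to\infty$,
\[
\sup_{0\leq t<t_c}\|F^c(t)-F^P(t)\|_{L^1_{x,v}}\to0\quad\Longleftrightarrow\quad\varkappa_c^2\min\{t_c/c^2,1\}\to0.
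\]
\end{corollary}

\begin{remark}\rm We comment on the assumptions.
\begin{itemize}
\item[(i).] The number $\delta$ does not depend on the wave. Any fixed $U_0\in H^N$ satisfies \eqref{H3} for large $c$, with $R=\Lambda$. The errors in Theorem \ref{Th2} are then $O(1/c)$ after the initial layer. If $U_0\neq0$, the limits $c\to\infty$ and $t\to\infty$ do not commute.
\item[(ii).] The first condition in \eqref{H3} concerns the shape of the wave and not its size. It holds for all multiples of $U_*$ with one value of $R$. So the theorems cover $U_0=\varkappa cU_*$ for small fixed $\varkappa$, and then $T_\infty$ is of order $c^2$. In that case $T(t)-T_0$ is of order one at the time $t=\varkappa^{-2}$, which is independent of $c$. Hence $\varkappa_c=o(c)$ is the sharp condition for the VPB limit on bounded intervals.
\item[(iii).] We treat only hard spheres of equal masses, Newtonian transport as in \cite{Guo,JLZ}, and $\overline{B_0}=0$.
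\end{itemize}
\end{remark}

\subsection{Main ideas}
The energy method of \cite{Guo,JLZ} leads to $\mathcal E'+\mathcal D\lesssim\sqrt{\mathcal E}\,\mathcal D$, which is useless for large $E$. But $E_T=-\partial_ta$, where the potential $a$ has size $\eta$. We therefore use the canonical momentum $v\pm a$, as in the oscillating frame of \cite{DO,Si} and, for the collisionless system, in \cite{HNR}. We also divide it by the thermal speed $\theta(t)$, which may grow to order $c$. This removes $E_T$ from the kinetic equation. Three difficulties remain.

First, the two species now collide with a relative shift, which is unbounded in Gaussian weighted spaces. So we use polynomial weights. However, the waves are damped only at the rate $(c|k|)^{-2}$, and no derivative can be lost in the linear terms. This requires the symmetry of the Gaussian space. We reconcile the two by splitting each derivative of the perturbation, following Caflisch \cite{Ca} (see also \cite{GMM,CDL}). The splitting is arranged so that the polynomial part is quadratically small after the initial layer.

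Second, the current contains the product of $a$ with the density fluctuation, which scatters the waves. In the energy estimate this term is multiplied by the large field. We remove it by a normal form in the sense of \cite{Sh}. There is no small divisor, because resonant scattering preserves $|k|$.

Third, the waves push the plasma as well as heat it. We must show that the drift stays below the thermal speed, and for this we need a lower bound on the heating. The absorption law is therefore proved inside the continuity argument. It rests on the fact that $a$ is, up to a small error, the time derivative of a much smaller quantity.

Section 3 proves Theorem \ref{Th1}. Section 4 proves Theorem \ref{Th2} and Corollary \ref{Cor}. The collision estimates and the local existence theory are in the Appendix.

\section{The proof of Theorem \ref{Th1}}

We consider the local solution given by Lemma \ref{local}. The transport fields below are locally Lipschitz and grow linearly in the velocity, so the energy identities are justified by the usual mollification.

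\subsection{Reformulation}
Define $a=\PP a$ by $\nabla\times a=\epsilon B$. Then $\partial_ta=-E_T$. Define $u(t)$ and $\theta(t)>0$ by
\[
2u=\sum_\pm\iint(v\pm a)F_\pm,\qquad6\theta^2=\sum_\pm\iint|v\pm a-u|^2F_\pm.
\]
We use the time $s=\int_0^t\theta$, and from now on a prime denotes $\partial_s$. Put
\[
F_\pm=\theta^{-3}G_\pm(s,x,\xi),\qquad\xi=\frac{v\pm a-u}\theta,\qquad G_\pm=\mu+g_\pm,
\]
\[
b=\frac a\theta,\qquad e=\frac{E_L}{\theta^2},\qquad\tu=\frac u\theta,\qquad\vartheta=\frac{\theta'}\theta,\qquad\varpi=\frac{u'}\theta.
\]
By construction,
\begin{equation}\label{orth}
\iint g_\pm=0,\qquad\sum_\pm\iint\xi g_\pm=0,\qquad\sum_\pm\iint|\xi|^2g_\pm=0.
\end{equation}
Along a trajectory, $\frac d{dt}(v\pm a)=\pm(E_L+(\nabla a)v)$, where $((\nabla a)v)_i=\partial_ia\cdot v$. Hence \eqref{VMB} becomes
\begin{equation}\label{G}
G_\pm'+V_\pm\cdot\nabla_xG_\pm+\nabla_\xi\cdot(Y_\pm G_\pm)=Q_\pm:=Q(G_\pm,G_\pm+\tau_\pm G_\mp),
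\end{equation}
where
\[
V_\pm=\tu+\xi\mp b,\qquad Y_\pm=\pm e\pm(\nabla b)V_\pm-\vartheta\xi-\varpi,\qquad\tau_\pm\psi(\xi)=\psi(\xi\mp2b).
\]
The field $(V_\pm,Y_\pm)$ has divergence $-3\vartheta$. Write
\[
\mathcal T=(\tu+\xi)\cdot\nabla_x+Z,\qquad Z_\pm=\mp b\cdot\nabla_x+Y_\pm\cdot\nabla_\xi,
\]
\[
\mathcal L=\nu-K,\qquad\nu=2\nu[\mu]\sim\jb\xi,\qquad K_\pm g=2Q^+(g_\pm,\mu)+Q(\mu,g_++g_-).
\]
Then
\begin{equation}\label{g}
g'+\mathcal Tg+\mathcal Lg=qS+\mathcal N,
\end{equation}
with
\begin{align*}
S&=\big\{e+\nabla(b\cdot(\tu+\xi))\big\}\cdot\xi\mu+2Q(\mu,b\cdot\xi\mu),\\
\mathcal N_\pm&=-\big\{\xi\cdot(\nabla b)b+\varpi\cdot\xi+\vartheta(|\xi|^2-3)\big\}\mu+3\vartheta g_\pm+Q(\mu,\tau_\pm\mu-\mu\mp2b\cdot\xi\mu)\\
&\quad+Q(g_\pm,\tau_\pm\mu-\mu)+Q(\mu,\tau_\pm g_\mp-g_\mp)+Q(g_\pm,g_\pm+\tau_\pm g_\mp).
\end{align*}
Since $Q(\xi\mu,\mu)+Q(\mu,\xi\mu)=0$, we have
\begin{equation}\label{Lb}
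2qQ(\mu,b\cdot\xi\mu)=\mathcal L(q\,b\cdot\xi\mu).
\end{equation}

Next put
\[
\sn=\int(g_++g_-)d\xi,\qquad J[g]=\int\xi(g_+-g_-)d\xi,\qquad X=J[g]+\tu\rho.
\]
The rescaled current is $\sj=j/\theta=X-2b-\sn b$. The Maxwell equations give
\begin{gather}
\theta^2\nabla\cdot e=\rho,\qquad(\theta^2e)'=-(I-\PP)\sj,\qquad a'=-E_T/\theta,\label{field}\\
b=z'+\epsilon^2(-\Delta)^{-1}\PP\sj,\qquad z:=\epsilon^2(-\Delta)^{-1}E_T.\label{osc}
\end{gather}
Finally, multiply \eqref{G} by $\xi$ and by $|\xi|^2/2$, integrate and sum. We use \eqref{orth}, the identities $\overline{\rho e}=\overline{(\nabla b)b}=0$, and the fact that collisions conserve $\sum_\pm\int V_\pm G_\pm$ and $\sum_\pm\int|V_\pm|^2G_\pm$. This gives
\begin{equation}\label{mod}
\begin{aligned}
2\varpi&=\overline{(\nabla b)(X-\sn b)},\\
6\vartheta&=(e,J[g])+\sum_\pm\pm\iint\big\{\xi\cdot(\nabla b)V_\pm\,g_\pm+b\cdot\xi\,Q_\pm\big\}.
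\end{aligned}
\end{equation}

\subsection{The a priori assumptions}
Let $\sigma=\epsilon^2s$ and
\[
\sT(\sigma)=T_0+\frac13\sum_mw_m(0)\big(1-e^{-\Gamma\sigma/m}\big),\qquad\Theta^2=1+\Lambda^2\min\{\sigma,1\}.
\]
We have $T_0=1+O(\delta)$ and $\frac1{2m}\min\{\sigma,1\}\leq1-e^{-\Gamma\sigma/m}\leq\Gamma\min\{\sigma,1\}$. So \eqref{H3} gives
\begin{equation}\label{Theta}
R^{-2}\Theta^2\lesssim\sT(\sigma)\lesssim\Theta^2.
\end{equation}
In what follows $p\in\{M,N\}$, $\phi_N=1$ and $\phi_M=(1+\sigma)^{-2}$. We assume on an interval $[0,s_*]$ that
\begin{gather}
\theta\big(\|g\|_{N,\ell}+\|e\|_{H^N}\big)\leq\delta_1,\label{A1}\\
\|U\|_{H^p}\leq A\Lambda\phi_p\qquad(p=M,N),\label{A2}\\
\tfrac12\sT(\sigma)\leq\theta^2\leq2\sT(\sigma),\qquad|u|\leq\theta.\label{A3}
\end{gather}
The constants are chosen in this order: $\delta_1$ and $\lambda_0$ small, $A\geq1$ large, $\delta\ll\delta_1$, and last $\eta_R$. In particular we may assume that $\zeta:=A\eta\leq\delta$ and $\eta^2\leq\lambda_0$. The constants in $\lesssim$ do not depend on $A$, $\delta$ or $R$. Put
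\[
y_p=\|g\|_{p,\ell}+\|e\|_{H^p}+\|b\|_{H^{p+1}},\qquad\fl=(1+\lambda_0s)^{-10},\qquad\fm_p=\delta\fl+\zeta\theta^{-1}\phi_p.
\]
The assumptions imply
\begin{equation}\label{basic}
\begin{gathered}
\tfrac14\leq\theta^2\lesssim1+\eta^2s,\qquad\epsilon\theta\lesssim\eta,\qquad\theta y_N\lesssim\delta_1,\qquad\theta\fm_p\lesssim\delta\phi_p,\\
\|a\|_{H^{p+1}}+\epsilon\|E_T\|_{H^p}+c\|z\|_{H^{p+2}}\lesssim\zeta\phi_p\leq\theta\fm_p.
\end{gathered}
\end{equation}

We shall use that the shift $\psi\mapsto\psi(x,\xi+d(x))$ is bounded on $H^p_l$ when $\|d\|_{H^{N+1}}\lesssim1$. Indeed, the derivatives of $d$ of order less than $N$ are bounded. One of order $N$ occurs in the chain rule only multiplied by $\nabla_\xi\psi$, for which $\sup_x|\nabla_\xi\psi|_l\lesssim\|\psi\|_{3,l}$. In particular $y_N(0)\lesssim\delta+\eta$, and \eqref{A1}--\eqref{A3} hold strictly at $s=0$.

\begin{lemma}\label{nonlin}
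We have $|\vartheta|+|\varpi|\lesssim y_M^2$. For $|\alpha|+|\beta|\leq p$, the function $\mathcal N^\alpha_\beta=\partial^\alpha_\beta\mathcal N-[\partial^\alpha_\beta,Z]g$ satisfies
\[
\|\mathcal N^\alpha_\beta\|_{0,\ell-1}\lesssim y_My_p,\qquad\|\mathcal N^\alpha_\beta\|_{0,\ell-1/2}\lesssim y_p\big(y_p+\|g\|_{p,\ell+1/2}\big).
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{mod}, since $\|\int\xi Q_\pm d\xi\|\lesssim y_M$. To treat $\mathcal N$, expand $\tau_\pm\mu$ by Taylor's formula and write
\[
\tau_\pm g-g=\nabla_\xi\cdot\Big(\mp2b\int_0^1g(x,\xi\mp2\iota b)\,d\iota\Big).
\]
By Lemma \ref{coll} (iii), the operator $Q(\mu,\nabla_\xi\cdot\,)$ maps $H^p_l$ to $H^p_{l-1}$. The coefficients of $Z$ are affine in $\xi$, and they are $O(y_p)$ in $H^p_x$. Thus, by Lemma \ref{coll} (i), every term of $\mathcal N^\alpha_\beta$ is bounded by a product of two factors, with the loss of one power of $\jb\xi$ on at most one of them. Each factor is a derivative of order at most $p$ of a function controlled by $y_p$. Their total order is at most $p+1$, so one of them has order at most $\lceil N/2\rceil\leq M-2$. We estimate that factor in $L^\infty_x$ and the other in $L^2_x$.
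\end{proof}

\subsection{Estimates on the distribution function}
We recall the following facts from \cite[Lemma 1]{Guo} and Grad's classical theory. The operator $L=\mu^{-1/2}\mathcal L\mu^{1/2}$ is self-adjoint on $L^2_\xi\times L^2_\xi$, and $\nu-L$ is bounded. The kernel of $L$ is spanned by $[1,0]\sqrt\mu$, $[0,1]\sqrt\mu$, $[1,1]\xi_i\sqrt\mu$ and $[1,1]|\xi|^2\sqrt\mu$. If $\bP$ is the orthogonal projection onto the kernel, then $(Lh,h)\geq\lambda\|\IP h\|^2$.

Let $1_<$ and $1_>$ be the indicator functions of $\{|\xi|\leq R_0\}$ and of its complement. By Lemma \ref{coll} (ii) we can fix $\ell_0$, and then $R_0$, so that
\begin{equation}\label{Ksmall}
|K(1_>\psi)|_{\ell-1}\leq\tfrac12\inf(\nu/\jb\xi)\,|\psi|_\ell.
\end{equation}
For each $|\alpha|\leq N$ we split $g_\alpha=r+\sqrt\mu\,h$, where
\begin{align}
r'+\mathcal Tr+\nu r-K(1_>r)&=\mathcal N^\alpha_0+\tfrac12Y\cdot\xi\sqrt\mu\,h,&r(0)&=g_\alpha(0),\label{r}\\
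h'+\mathcal Th+Lh&=\mu^{-1/2}\{qS_\alpha+K(1_<r)\},&h(0)&=0.\label{h}
\end{align}
To define the splitting, substitute $r=g_\alpha-\sqrt\mu\,h$ in \eqref{h}. Since $\mu^{-1/2}K1_<$ is bounded on $L^2$, this is a damped transport equation for $h$ with a bounded perturbation, and it is uniquely solvable in $L^2$. Then \eqref{r} follows from \eqref{g}. We write $r^\alpha,h^\alpha$ when the index matters, and we put $\|r\|_*=\|r\|_{0,\ell-1/2}$ and $J_h=J[\sqrt\mu\,h]$.

The next lemma is a version of the macroscopic estimates of \cite{Guo2,DS}, in the algebraic form of \cite{Vi}.

\begin{lemma}\label{macro}
There is a bounded quadratic form $\mathcal I$ on $L^2_{x,\xi}$ such that
\[
\mathcal I(h)'+\lambda\|h\|^2\lesssim\|\IP h\|^2+\|b_\alpha\|^2+\|r\|_*^2.
\]
\end{lemma}
\begin{proof}
Write \eqref{h} as $h'+(\tu+\xi)\cdot\nabla_xh+Lh=q\,e_\alpha\cdot\xi\sqrt\mu+\mathsf R$. Any moment of $\mathsf R$ against a polynomial times $\sqrt\mu$ is bounded in $H^{-1}_x$ by $C(\|b_\alpha\|+\|r\|_*+y_M\|h\|)$.

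For $k\neq0$ let $\mathsf A$ be multiplication by $\xi\cdot k/|k|$, and put $M_1=\IP\mathsf A\bP$ and $M_2=M_1\mathsf A\bP$. An element of $\ker L$ annihilated by $M_1$ is a multiple of $[1,1]\sqrt\mu$, and $M_2$ does not annihilate this function. Hence $|M_1\psi|_0^2+|M_2\psi|_0^2\geq\lambda|\bP\psi|_0^2$. With the Hermitian product in $\xi$, define
\[
I_1=|k|^{-1}\mathrm{Re}\jb{iM_1\hat h,\IP\hat h},\qquad I_2=|k|^{-1}\mathrm{Re}\jb{iM_2\hat h,M_1\hat h}.
\]
The term $\tu\cdot\nabla_x$ does not contribute to their derivatives. The field $e_\alpha$ contributes only to $I_1'$. Let $\rho_h$ and $\rho_r$ be the charge densities of $\sqrt\mu\,h$ and $r$. By \eqref{field}, this contribution is
\[
-\theta^{-2}|k|^{-2}\big\{|\hat\rho_h|^2+\mathrm{Re}(\hat\rho_h\hat\rho_r^*)\big\}\lesssim|\hat h|_0|\hat\rho_r|.
\]
Therefore
\begin{align*}
I_1'+|M_1\hat h|_0^2&\lesssim|\hat h|_0\big(|\IP\hat h|_0+d_k\big),\\
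I_2'+|M_2\hat h|_0^2&\lesssim|\hat h|_0\big(|M_1\hat h|_0+|\IP\hat h|_0+d_k\big),
\end{align*}
where $\|(d_k)\|_{\ell^2}\lesssim\|b_\alpha\|+\|r\|_*+y_M\|h\|$. For $k=0$, \eqref{orth} gives $|\bP\bar h|_0\lesssim\|r\|_*$. Take $\mathcal I=\sum_{k\neq0}(I_1+\kappa I_2)$ with $\kappa$ small, and use $y_M\lesssim\delta_1$.
\end{proof}

\begin{proposition}\label{kin}
For $p=M,N$ and $|\alpha|\leq p$,
\[
y_p+\|h^\alpha\|\lesssim\fm_p,\qquad\|r^\alpha\|_*\lesssim\delta\fl+\fm_M\fm_p.
\]
\end{proposition}
\begin{proof}
{\bf Step 1.} We first estimate $g$ in $H^p_\ell$. Integration by parts gives $|(\mathcal T\psi,\jb\xi^{2\ell}\psi)|\lesssim y_M\|\psi\|_{0,\ell}^2$. Lemma \ref{coll} (ii) and interpolation of the weights give
\[
(\mathcal L\psi,\jb\xi^{2\ell}\psi)\geq\lambda\|\psi\|_{0,\ell+1/2}^2-C\|\psi\|^2.
\]
For $\beta\neq0$, Lemma \ref{coll} (i), (iii) gives
\[
\big\|\partial^\alpha_\beta(\xi\cdot\nabla_x+\mathcal L)g-(\xi\cdot\nabla_x+\nu)\partial^\alpha_\beta g\big\|_{0,\ell-1/2}\lesssim\sum_{\substack{|\beta_1|<|\beta|\\|\alpha_1|+|\beta_1|\leq p}}\|\partial^{\alpha_1}_{\beta_1}g\|_{0,\ell+1/2}.
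\]
Let $\mathcal A_p=\sum_{|\alpha|+|\beta|\leq p}\kappa^{|\beta|}\|\partial^\alpha_\beta g\|_{0,\ell}^2$ with $\kappa$ small. From \eqref{g} and Lemma \ref{nonlin} we obtain, for $\delta_1$ small,
\begin{equation}\label{k1}
\mathcal A_p'+\lambda\|g\|_{p,\ell+1/2}^2\lesssim\sum_{|\alpha|\leq p}\big(\|h^\alpha\|^2+\|r^\alpha\|_*^2\big)+|\bar e|^2+\|b\|_{H^{p+1}}^2.
\end{equation}
Here we used that $\tilde e=e-\bar e$ satisfies $\theta^2\|\tilde e_\alpha\|\lesssim\|\rho_\alpha\|\lesssim\|h\|+\|r\|_*$.

{\bf Step 2.} Multiply \eqref{r} by $\jb\xi^{2\ell-1}r$. By \eqref{Ksmall} and Lemma \ref{nonlin},
\begin{equation}\label{k2}
(\|r\|_*^2)'+\lambda\|r\|_*^2\lesssim y_M^2\big(y_p^2+\|h\|^2\big).
\end{equation}
From \eqref{h}, \eqref{field} and $(\tilde e_\alpha,\tu\rho_\alpha)=0$ we get
\begin{align*}
(\|h\|^2)'+2(Lh,h)&\leq2(e_\alpha,J_h)+C\|h\|\big(\|b_\alpha\|_{H^1}+\|r\|_*+|\vartheta|\|h\|\big),\\
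(\theta^2\|\tilde e_\alpha\|^2)'&=-2\big(\tilde e_\alpha,J_h+J[r]-\partial^\alpha(\sn b)\big)-2\vartheta\theta^2\|\tilde e_\alpha\|^2.
\end{align*}
Note that $\theta^2|\vartheta|\lesssim\delta_1^2$. By Lemma \ref{macro}, for small $\kappa$, the functional $\mathcal H_\alpha=\|h\|^2+\theta^2\|\tilde e_\alpha\|^2+\kappa\mathcal I(h)$ satisfies
\begin{equation}\label{k3}
\mathcal H_\alpha'+\lambda\|h\|^2\leq2\,\overline{e_\alpha}\cdot\overline{J_h}+C\big(\|r\|_*^2+\|b\|_{H^{p+1}}^2\big).
\end{equation}
The first term on the right is present only for $\alpha=0$.

{\bf Step 3.} The mean field relaxes slowly when $\theta$ is large, so we treat it separately. Take $\alpha=0$. The means of \eqref{field} and \eqref{h} give
\begin{align*}
\theta^2\bar e'&=-\overline{J_h}+O\big(\|r\|_*+\|b\|+\delta_1^2|\bar e|\big),\\
\overline{J_h}\,'&=2\bar e+O\big(\|h\|+\|r\|_*+\|b\|\big).
\end{align*}
Hence
\begin{equation}\label{k4}
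\begin{aligned}
(\theta^2|\bar e|^2)'&\leq-2\bar e\cdot\overline{J_h}+C|\bar e|\big(\|r\|_*+\|b\|+\delta_1^2|\bar e|\big),\\
-(\bar e\cdot\overline{J_h})'+|\bar e|^2&\lesssim\|h\|^2+\|r\|_*^2+\|b\|^2.
\end{aligned}
\end{equation}
Define
\[
\mathcal F=\kappa_1\mathcal A_p+\sum_{|\alpha|\leq p}\big(\mathcal H_\alpha+C_1\|r^\alpha\|_*^2\big),\qquad\widetilde{\mathcal F}=\mathcal F+\theta^2|\bar e|^2-\kappa_2\,\bar e\cdot\overline{J_{h^0}}.
\]
Choose successively $\kappa_2$ small, $C_1$ large, $\kappa_1$ small and $\delta_1$ small. Then
\[
\mathcal F\sim\|g\|_{p,\ell}^2+\sum_{|\alpha|\leq p}\big(\|h^\alpha\|^2+\|r^\alpha\|_*^2\big),\qquad\widetilde{\mathcal F}\sim\mathcal F+\theta^2|\bar e|^2,
\]
and \eqref{k1}--\eqref{k4} yield
\begin{equation}\label{k5}
\widetilde{\mathcal F}'+\lambda\theta^{-2}\widetilde{\mathcal F}\lesssim\fm_p^2,\qquad\mathcal F'+\lambda\mathcal F\lesssim\fm_p^2+|\bar e|^2.
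\end{equation}
By \eqref{basic}, the logarithmic derivatives of $\theta$, $\fl$ and $\phi_p$ are $O((\delta_1^2+\lambda_0)\theta^{-2})$. For $\delta_1$ and $\lambda_0$ small, they are much smaller than the damping rates in \eqref{k2} and \eqref{k5}. Since $\widetilde{\mathcal F}(0)\lesssim\delta^2$, a large multiple of $\theta^2\fm_p^2$ is a supersolution of the first inequality in \eqref{k5}. Thus $|\bar e|\lesssim\fm_p$. In the same way the second inequality gives $\mathcal F\lesssim\fm_p^2$, and then \eqref{k2} gives the bound on $r$.
\end{proof}

\subsection{Lyapunov-type inequalities for the waves}
We begin with the scattering term.

\begin{lemma}\label{NF}
Let $\chi$ be a real function on the positive integers. Then $(\sn a,\chi(-\Delta)a')=\mathcal C'+\mathcal R$, where $\mathcal C$ and $\mathcal R$ are linear in $\chi$, and
\[
|\mathcal C|+|\mathcal R|\lesssim
\begin{cases}
\theta^2\fm_M\fm_p^2&\text{if }\chi(m)=m^p,\\
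\zeta\phi_M\theta\fm_M^2&\text{if }|\chi|\leq1.
\end{cases}
\]
\end{lemma}
\begin{proof}
Put $\chi[m,m_1]=(\chi(m)-\chi(m_1))/(m-m_1)$ for $m\neq m_1$, and $\chi[m,m]=0$. Define
\[
\mathsf B(n;X_1,X_2)=\sum_{k,k_1\neq0}\chi[|k|^2,|k_1|^2]\,\hat n(k-k_1)\,\hat X_1(k_1)\cdot\hat X_2(-k),
\]
\[
\mathsf P(n;X_1,X_2)=(nX_1,\chi(-\Delta)X_2)+\mathsf B(n;-\Delta X_1,X_2).
\]
The symbol of $\mathsf P$ is $(m\chi(m)-m_1\chi(m_1))/(m-m_1)$ off the diagonal and $\chi(m)$ on it. So both forms are symmetric in $X_1,X_2$. Since $-\Delta a=\epsilon^2\theta(E_T'+\PP\sj)$ and $a'=-E_T/\theta$,
\[
(\sn a,\chi(-\Delta)a')=\mathsf P(\sn;a,a')+\epsilon^2\mathsf B(\sn;E_T'+\PP\sj,E_T).
\]
This equals $\mathcal C'+\mathcal R$ with
\begin{align*}
2\mathcal C&=\mathsf P(\sn;a,a)+\epsilon^2\mathsf B(\sn;E_T,E_T),\\
2\mathcal R&=-\mathsf P(\sn';a,a)-\epsilon^2\mathsf B(\sn';E_T,E_T)+2\epsilon^2\mathsf B(\sn;\PP\sj,E_T).
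\end{align*}
The continuity equation and Proposition \ref{kin} give $\|\sn\|_{H^p}+\|\sn'\|_{H^{p-1}}+\|\sj\|_{H^p}\lesssim\fm_p$.

If $\chi(m)=m^p$, the symbols of $\mathsf P$ and $\mathsf B$ are bounded by $C(|k|+|k_1|)^{2p}$ and $C(|k|+|k_1|)^{2p-2}$. We estimate the factor of lowest frequency in $H^2$. The other two have frequencies comparable to $|k|+|k_1|$, so the derivatives can be shared between them at will. For instance,
\[
|\mathsf P(\sn';a,a)|\lesssim\|\sn'\|_{H^2}\|a\|_{H^p}^2+\|\sn'\|_{H^{p-1}}\|a\|_{H^{p+1}}\|a\|_{H^2}.
\]
If $|\chi|\leq1$, then $|\chi[m,m_1]|\leq2$, because $m$ and $m_1$ are integers. In both cases the claim follows from \eqref{basic}.
\end{proof}

\begin{lemma}\label{wave}
Let $\fe_p=\theta^2\fm_p(\delta\fl+\fm_M\fm_p)$. For $p=M,N$ there is a functional $\mathcal E_p$ with
\begin{gather*}
\big|\mathcal E_p-\tfrac12\|U\|_{\dot H^p}^2\big|\lesssim\eta\|U\|_{\dot H^p}^2+\phi_p^2,\\
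\mathcal E_p'+\lambda\epsilon^2\|U\|_{\dot H^{p-1}}^2\lesssim\fe_p+\epsilon\theta\fm_M^2\|U\|_{H^p}^2.
\end{gather*}
\end{lemma}
\begin{proof}
We write $\doteq$ and $\dle$ for relations which hold up to a term $\mathcal C'+\mathcal R$ with $|\mathcal C|\lesssim\theta^2\fm_p^2$ and $|\mathcal R|\lesssim\fe_p$. Such a $\mathcal C$ is $O(\phi_p^2)$ and will be included in $\mathcal E_p$. Since $|\vartheta|\lesssim\fm_M^2$, the terms arising from derivatives of powers of $\theta$ are always of the type $\mathcal R$. Let $|\alpha|=p$.

{\bf Step 1.} Put $f=h-q\,b_\alpha\cdot\xi\sqrt\mu$ and $\mathsf E=E_\alpha+\epsilon u\times B_\alpha$. We have
\[
b'=-\theta^{-2}E_T-\vartheta b,\qquad\nabla(b\cdot\tu)-\tu\cdot\nabla b=\theta^{-2}\epsilon u\times B.
\]
Together with \eqref{Lb}, this turns \eqref{h} into
\[
f'+\mathcal Tf+Lf=q(\theta^{-2}\mathsf E+\vartheta b_\alpha)\cdot\xi\sqrt\mu-Z(q\,b_\alpha\cdot\xi\sqrt\mu)+\mu^{-1/2}K(1_<r).
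\]
Multiply by $\theta^2f$ and put $J_f=J[\sqrt\mu f]=J_h-2b_\alpha$. Proposition \ref{kin} gives
\begin{equation}\label{w1}
\theta^2(Lf,f)\doteq(\mathsf E,J_f).
\end{equation}
Next let $\mathcal W_\alpha=\frac12\|[E_\alpha,B_\alpha]\|^2-\epsilon u\cdot\overline{E_\alpha\times B_\alpha}$. The energy and momentum identities for the linear equations \eqref{Max} give
\begin{equation}\label{w2}
\mathcal W_\alpha'=-(\mathsf E,\sj_\alpha-\tu\rho_\alpha)-\epsilon u'\cdot\overline{E_\alpha\times B_\alpha}.
\end{equation}
Here $\sj_\alpha-\tu\rho_\alpha=J_f+J[r]-\partial^\alpha(\sn b)$. Thus the large term $(\mathsf E,J_f)$ cancels when we add \eqref{w1} and \eqref{w2}. We also have
\[
\|\mathsf E+\theta a_\alpha'\|\lesssim\theta^2\fm_p,\qquad\|E_{L,\alpha}\|\lesssim\fm_p,\qquad|u'|\lesssim\theta\fm_M^2,
\]
and, by \eqref{r},
\[
\|J[r]\|+\|J[r]'\|_{H^{-1}}+\|\partial^\alpha(\sn b)\|\lesssim\delta\fl+\fm_M\fm_p.
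\]
In particular $\theta(a_\alpha',J[r])\doteq-\theta(a_\alpha,J[r]')\doteq0$. Hence
\[
\mathcal W_\alpha'+\theta^2(Lf,f)\dle-(a_\alpha',\partial^\alpha(\sn a))+C\epsilon\theta\fm_M^2\|U\|_{H^p}^2.
\]
Sum over $|\alpha|=p$ with the weights $p!/\alpha!$. The first term on the right becomes $-(\sn a,(-\Delta)^pa')$, which is $\doteq0$ by Lemma \ref{NF}.

{\bf Step 2.} It remains to show that $(Lf,f)$ controls the waves. Put
\[
\mathcal D=\theta^2\big(\|h\|^2+\|b_\alpha\|^2\big)+\epsilon^2\|E_{T,\alpha}\|_{\dot H^{-1}}^2.
\]
From \eqref{h} and the formula for $\sj$,
\[
\|J_h'\|_{H^{-1}}+\|\sj_\alpha\|\lesssim\|h\|+\|b_\alpha\|+\delta\fl+\fm_M\fm_p.
\]
Moreover $\|z_\alpha\|_{H^1}\lesssim\epsilon^2\|E_{T,\alpha}\|_{\dot H^{-1}}$ and $\epsilon\theta\lesssim\eta$. So \eqref{osc} gives
\[
\theta^2(J_h,b_\alpha)\doteq-\theta^2(J_h',z_\alpha)+\epsilon^2\theta^2\big(J_h,(-\Delta)^{-1}\PP\sj_\alpha\big)\dle C\eta\mathcal D.
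\]
Since $2b_\alpha=J_h-J_f$ and $\|J_f\|\lesssim\|\IP f\|$, we deduce
\[
\theta^2\|b_\alpha\|^2\dle C\theta^2\|\IP f\|^2+C\eta\mathcal D.
\]
Using \eqref{osc} again, together with $-\theta a'=E_T$,
\[
\theta^2\|b_\alpha\|^2=\theta(a_\alpha,b_\alpha)\doteq\epsilon^2\|E_{T,\alpha}\|_{\dot H^{-1}}^2+O(\eta\mathcal D).
\]
Finally Lemma \ref{macro} gives $\theta^2\|h\|^2\dle C\theta^2(\|\IP f\|^2+\|b_\alpha\|^2)$. For small $\eta$, these three relations imply $\mathcal D\dle C\theta^2(Lf,f)$. As $\theta\|b_\alpha\|=\epsilon\|B_\alpha\|_{\dot H^{-1}}$, we have $\mathcal D\geq\epsilon^2\|U_\alpha\|_{\dot H^{-1}}^2$. Combining this with Step 1 and $\epsilon|u|\lesssim\eta$ proves the lemma.
\end{proof}

\begin{proposition}\label{Udecay}
For $p=M,N$ we have $\|U\|_{H^p}^2\lesssim(1+RA^4\eta)\Lambda^2\phi_p^2$.
\end{proposition}
\begin{proof}
By \eqref{basic}, $\phi_p^{-2}\fe_p\lesssim(1+s)^{-7}+\zeta^3\phi_M$. By \eqref{Theta} and \eqref{A3}, $\theta\gtrsim R^{-1}\Lambda\min\{\sigma,1\}^{1/2}$. Since $ds=\epsilon^{-2}d\sigma$,
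\[
\int_0^{s_*}\phi_p^{-2}\fe_p\,ds\lesssim1+A^3\eta\Lambda^2,\qquad\int_0^{s_*}\epsilon\theta\fm_M^2\,ds\lesssim\epsilon+\frac{\zeta^2R}{\epsilon\Lambda}\lesssim RA^2\eta.
\]
With \eqref{A2}, the right side in Lemma \ref{wave}, multiplied by $\phi_p^{-2}$, therefore has integral $O((1+RA^4\eta)\Lambda^2)$. This proves the case $p=N$.

For $p=M$, multiply the inequality of Lemma \ref{wave} by $(1+\sigma)^5$. For any $\kappa>0$,
\[
(1+\sigma)^4|k|^{2M}\leq\kappa(1+\sigma)^5|k|^{2M-2}+\kappa^{-4}|k|^{2N}.
\]
Hence the new term $5\epsilon^2(1+\sigma)^4\mathcal E_M$ is absorbed by the dissipation, up to $C\epsilon^2(1+\|U\|_{H^N}^2)$. Integration gives $(1+\sigma)^5\|U\|_{H^M}^2\lesssim(1+RA^4\eta)\Lambda^2(1+\sigma)$.
\end{proof}

\subsection{The absorption law}
In this subsection $C_R$ may depend on $A$, and $\fm=\fm_M$.

\begin{proposition}\label{absorb}
We have
\begin{gather}
\sum_m\big|w_m(s)-w_m(0)e^{-\Gamma\sigma/m}\big|\leq C_R\eta\theta^2,\label{a1}\\
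|u-u_0|\leq C_R\eta\theta,\qquad\Big|\frac{\theta^2}{\sT(\sigma)}-1\Big|\leq C_R\eta+C\delta^2(1+s)^{-10}.\label{a2}
\end{gather}
\end{proposition}
\begin{proof}
{\bf Step 1.} We compute $X'$. Let $d=v-v_*$ be the difference of two independent velocities with law $\mu$. Then $\mathbb E|d|^3=32/\sqrt\pi$. By \eqref{weak} and symmetry,
\[
\int\xi\,Q(\mu,b\cdot\xi\mu)d\xi=\frac\pi2\,\mathbb E\big[|d|\,d\,(b\cdot d)\big]=\frac\pi6\,\mathbb E|d|^3\,b=\frac\Gamma4b.
\]
Since $X=\sum_\pm\pm\int(\tu+\xi)g_\pm d\xi$ and $|\tu'|\lesssim\fm^2$, equation \eqref{g} gives
\begin{equation}\label{X}
X'=\Gamma b+2e+2\nabla(b\cdot\tu)+\Phi+O_{L^2}(\fm^2),
\end{equation}
where
\[
\Phi=-\sum_\pm\pm\int(\tu+\xi)\big\{(\tu+\xi)\cdot\nabla_xg_\pm+\mathcal L_\pm g\big\}d\xi.
\]
The field $E_T$ does not appear in \eqref{g}, so $\|g'\|_{1,\ell-1}\lesssim\fm$. Consequently $\|X\|+\|X'\|+\|\Phi\|+\|\Phi'\|\lesssim\fm$.

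{\bf Step 2.} Let $|\chi|\leq1$, and write $\chi$ also for $\chi(-\Delta)$. We write $\simeq$ for equality up to a term $\mathcal C'+\mathcal R$, linear in $\chi$, with $|\mathcal C|\lesssim\zeta\phi_M$ and $|\mathcal R|\lesssim\zeta\theta^2\fm^2$. By \eqref{Max},
\[
\sum_m\chi(m)w_m'=-(\chi E_T,\sj)=\theta(\chi a',X)-2(\chi a',a)-(\chi a',\sn a).
\]
The second term is a total derivative, and the third is treated by Lemma \ref{NF}. Both are $\simeq0$. The field $\chi a$ is orthogonal to $e$ and to gradients, so \eqref{X} gives
\[
\theta(\chi a',X)\simeq-\theta(\chi a,X')\simeq-\Gamma(\chi a,a)-\theta^2(\chi b,\Phi).
\]
Now use \eqref{osc} and $\|z\|\lesssim\epsilon\theta\fm\lesssim\eta\fm$. We find $\theta^2(\chi b,\Phi)\simeq-\theta^2(\chi z,\Phi')\simeq0$, and
\[
\epsilon^2(\chi(-\Delta)^{-1}B,B)=(\chi a,a)\simeq-\theta(\chi a',z)=\epsilon^2(\chi(-\Delta)^{-1}E_T,E_T).
\]
Thus $(\chi a,a)\simeq\epsilon^2\sum_m\chi(m)w_m/m$. Since $\chi$ is arbitrary, we have proved
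\[
w_m'+\frac{\Gamma\epsilon^2}mw_m=\mathcal C_m'+\mathcal R_m,\qquad\sum_m|\mathcal C_m|\lesssim\zeta\phi_M,\quad\sum_m|\mathcal R_m|\lesssim\zeta\theta^2\fm^2.
\]
Apply Duhamel's formula to $w_m-\mathcal C_m$. We have $\int_0^s\epsilon^2\phi_M\leq1$ and $\int_0^s\theta^2\fm^2\lesssim A^2\Theta^2$. So the left side of \eqref{a1} is $O(A^3\eta\Theta^2)$, and \eqref{a1} follows from \eqref{Theta} and \eqref{A3}.

{\bf Step 3.} By \eqref{mod}, \eqref{osc} and \eqref{basic},
\begin{align*}
\Big|\Big(u-\frac\theta2\overline{(\nabla z)X}\Big)'\Big|&\lesssim\theta\fm\big(\|z\|_{H^1}+\epsilon^2\fm+\|b\|_{H^3}^2\big)\\
&\lesssim\zeta(1+s)^{-9}+\big(\epsilon\zeta^2+\zeta^3\theta^{-2}\big)\phi_M^2.
\end{align*}
Also $|u(0)-u_0|+\theta|\overline{(\nabla z)X}|\lesssim\zeta$. Since $\int_0^\sigma\Lambda^2\Theta^{-2}\phi_M^2\,d\sigma\lesssim1+\log\Theta$, integration gives
\[
|u-u_0|\leq C_R\big(\eta+\epsilon\Theta^2+\eta\log\Theta\big)\leq C_R\eta\theta.
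\]

{\bf Step 4.} By \eqref{orth}, the kinetic energy is
\[
\frac12\sum_\pm\iint|v|^2F_\pm=3\theta^2+|u|^2-\theta^2(b,X)+\frac{\theta^2}2\overline{(2+\sn)|b|^2}.
\]
The last two terms are $O(\zeta)$, and $\|E_L\|^2\lesssim\theta^4\fm^2\lesssim\theta^2(\delta^2(1+s)^{-10}+\zeta^2)$. The conservation of energy \eqref{cons} gives
\[
3\theta^2=3T_0+\sum_m\big(w_m(0)-w_m(s)\big)+|u_0|^2-|u|^2+\theta^2\,O\big(\zeta+\delta^2(1+s)^{-10}\big).
\]
Inserting \eqref{a1} and Step 3 proves \eqref{a2}.
\end{proof}

\subsection{The proof of Theorem \ref{Th1}}
Choose $A$ so large that Proposition \ref{Udecay} gives \eqref{A2} with $A/2$ whenever $RA^4\eta\leq1$. By Proposition \ref{kin}, $\theta y_N\lesssim\delta$, which gives \eqref{A1} with $\delta_1/2$ for $\delta$ small. For $\delta$ and then $\eta_R$ small, \eqref{a2} gives \eqref{A3} with strict inequalities. By continuity, \eqref{A1}--\eqref{A3} hold as long as the solution exists.

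At each time we have $\theta^3F_\pm(x,u+\theta\xi)=G_\pm(x,\xi\pm b)$, which is $O(\delta)$-close to $\mu$ in $H^N_\ell$. Moreover $\epsilon\|U\|_{H^N}\leq\zeta$ and $\theta+\|E\|_{H^N}\lesssim A\Lambda$. So Lemma \ref{local} applies with $[u_*,\theta_*]=[u,\theta]$, and its existence time does not depend on the starting time. The solution is therefore global and unique. From now on $A$ is a fixed constant.

Since $s\geq t/2$, \eqref{A2} gives \eqref{Ubd}. The function $|u'|+|\theta'|\lesssim\theta\fm_M^2$ is integrable, so $u$ and $\theta$ converge. Since $y_M\lesssim\fm_M\to0$, the solution converges to a Maxwellian with zero field. Its parameters are determined by \eqref{cons}. \qed

\section{The proof of Theorem \ref{Th2}}

\subsection{Comparison with the effective system}
Let $\sigma_*(t)$ solve $\frac d{dt}\sigma_*=\epsilon^2\sqrt{\sT(\sigma_*)}$ with $\sigma_*(0)=0$. The solution of \eqref{eff} is
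\[
W_m=w_m(0)e^{-\Gamma\sigma_*/m},\qquad T=\sT(\sigma_*).
\]
The function $\sT$ is positive, increasing and concave. Hence
\[
\frac{d\sT}{d\sigma}\leq\min\Big\{C\Lambda^2,\frac\sT\sigma\Big\},\qquad\epsilon^2t=\int_0^{\sigma_*}\sT^{-1/2}d\sigma\leq\frac{2\sigma_*}{\sqrt{\sT(\sigma_*)}}.
\]
It follows that
\begin{equation}\label{slow}
0\leq\frac d{dt}\log T\lesssim\frac{\eta^2}{1+\eta^2t}.
\end{equation}
Define $\tilde t(t)$ by $\sigma(t)=\sigma_*(\tilde t)$. Then $d\tilde t/dt=\theta/\sqrt{\sT(\sigma)}$. By \eqref{A3} and \eqref{a2}, $\tilde t\geq t/2$ and $|\tilde t-t|\leq C_R\eta t+C$. Therefore \eqref{slow} gives $|\log T(\tilde t)-\log T(t)|\leq C_R\eta$. All the $W_m$ are nonincreasing, so
\[
\sum_m|W_m(\tilde t)-W_m(t)|=3|T(\tilde t)-T(t)|\leq C_R\eta T(t).
\]
With \eqref{a1} this proves \eqref{Th2a}.

The first term inside the norm in \eqref{Th2b} equals
\[
\varrho^3(\mu+g_\pm)\Big(x,\varrho\xi+\frac{u_0-u}\theta\pm b\Big),\qquad\varrho=\frac{\sqrt{T(t)}}\theta\sim1.
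\]
By \eqref{a2} and Proposition \ref{kin}, each of $|\varrho-1|$, $|u-u_0|/\theta$, $\|b\|_{H^{N+1}}$ and $\|g\|_{N,\ell}$ is at most $C_R\eta+C(1+t)^{-10}$. This proves \eqref{Th2b}. \qed

\subsection{The proof of Corollary \ref{Cor}}
The data satisfy \eqref{H3} for large $c$ with a fixed $R$, and $\eta\to0$. On a bounded time interval, $\theta$ is bounded by \eqref{basic}. The function $g$ is bounded in $L^\infty H^N_\ell$ and, by \eqref{k1}, in $L^2H^N_{\ell+1/2}$. The derivative $g'$ is bounded in $L^\infty H^{N-1}_{\ell-1}$. The functions $u,\theta,e$ are uniformly Lipschitz in time, and $b\to0$.

By Ascoli's theorem, a subsequence converges locally uniformly in time. The limit solves \eqref{G} and the first two equations of \eqref{field} with $b=0$. These are the equations \eqref{VPB} in the rescaled variables. The arguments for continuity and uniqueness in Appendix B apply to \eqref{VPB} with $B=0$. Hence the limit $F^P$ is the unique solution, and $F^c\to F^P$ in $C([0,t_1];L^1)$ for every $t_1$.

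By \eqref{Th2b} and \eqref{slow},
\begin{gather*}
\|F^c_\pm(t)-\mathcal M_{u_0,T(t)}\|_{L^1}\leq C_R\eta+C(1+t)^{-10},\\
\|F^P_\pm(t)-\mathcal M_{u_0,T_0}\|_{L^1}\leq C(1+t)^{-10},
\end{gather*}
and $T(t_1)\to T_0$ for each fixed $t_1$. Splitting the time interval at a large $t_1$, we see that $F^c-F^P\to0$ uniformly on $[0,t_c)$ if and only if $T(t_c)\to T_0$. Now $T-T_0$ is comparable to $\varkappa_c^2\min\{\sigma_*,1\}$, with constants depending on $U_*$, and
\[
\epsilon^2t\sqrt{T_0}\leq\sigma_*(t)\leq\epsilon^2t\sqrt{T(t)}.
\]
So $T(t_c)\to T_0$ if and only if $\varkappa_c^2\min\{\epsilon^2t_c,1\}\to0$. \qed

\section{Appendix}

\subsection{Appendix A: the collision operator}
The following estimates are of a known type: (i) is a Young inequality \cite{AC}, (ii) is a Povzner estimate \cite{GMM}, and (iii) is a case of the regularity theorem of Lions \cite{Li}. We include proofs because we need these particular weights. Recall that translation invariance gives the Leibniz rule for $\partial_vQ(\varphi,\psi)$.

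\begin{lemma}\label{coll}
There is an absolute constant $C_0$ such that, for $l\geq4$,
\begin{itemize}
\item[(i).] $|Q^+(\varphi,\psi)|_{l-1}+|\varphi\nu[\psi]|_{l-1}\leq C_l\big(|\varphi|_l|\psi|_3+|\varphi|_3|\psi|_l\big)$;
\item[(ii).] $|K\varphi|_{l-1}\leq C_0l^{-1}|\varphi|_l+C_l|\varphi|_{l-1}$;
\item[(iii).] $|Q(\mu,\partial_{v_i}\varphi)|_{l-1}+|K\partial_{v_i}\varphi|_{l-1}\leq C_l|\varphi|_l$.
\end{itemize}
\end{lemma}
\begin{proof}
The loss terms are immediate, so we consider $Q^+$. For hard spheres,
\begin{equation}\label{weak}
\int Q^+(\varphi,\psi)\Psi\,dv=\frac12\iint|v-v_*|\varphi(v)\psi(v_*)\int_{\mathbb S^2}\Psi(v')\,d\varsigma\,dvdv_*,
\end{equation}
where now $v'=\frac12(v+v_*+|v-v_*|\varsigma)$. In particular $Q^+$ is symmetric. Write $v'-v_*=\iota|v-v_*|n$ with $|n|=1$. Then $n\cdot(v-v_*)=\iota|v-v_*|$, and $d\varsigma=4\iota\,d\iota\,d\gamma$, where $0<\iota<1$ and $\gamma$ is the azimuth. For fixed $v_*$ and $\iota$, the map $\Psi\mapsto\frac1{2\pi}\int\Psi(v')d\gamma$ is a dilation composed with an average over circles on spheres. Its norm on $L^2(\R^3)$ is therefore at most $\iota^{-3/2}$.

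For (i) we may restrict to $|v_*|\leq|v|$ by symmetry. There $|v-v_*|\jb{v'}^{l-1}\leq C_l\jb v^l$, and it suffices to note that $\int_0^1\iota^{-1/2}d\iota<\infty$. For (ii), the bound $\jb{v'}\leq\iota\jb v+3\jb{v_*}$ gives
\[
|v-v_*|\jb{v'}^{l-1}\leq\iota^{l-1}\jb v^l+C_l\jb{v_*}^l\jb v^{l-1}.
\]
Since $\int_0^1\iota^{l-3/2}d\iota\leq2/l$, (ii) follows.

For (iii) we use Carleman's representation
\[
Q^+(\varphi,\mu)(v)=\int\mathsf k(v,y)\varphi(y)dy,\qquad\mathsf k=\sqrt{2/\pi}\;\varrho^{-1}e^{-\mathsf z^2/2},
\]
where $y=v+\varrho n$, $\varrho>0$, $|n|=1$ and $\mathsf z=v\cdot n$. We have $|\nabla_y\mathsf k|\leq C\jb v\varrho^{-2}e^{-\mathsf z^2/3}$. Thus it suffices to apply Schur's test to the kernel $\varrho^{-2}e^{-\mathsf z^2/3}(\jb v/\jb y)^l$. Note that
\[
\jb y^2=\jb v^2-\mathsf z^2+(\mathsf z+\varrho)^2\geq\jb v^2\jb{\mathsf z}^{-2}+(\mathsf z+\varrho)^2.
\]
The integral of the kernel in $v$ is at most $\iint e^{-\mathsf z^2/3}\jb{\mathsf z}^ld\varrho\,dn\leq C_l$, because $\mathsf z=y\cdot n-\varrho$. Its integral in $y$ is at most $C_l\jb v\int_{\mathbb S^2}e^{-\mathsf z^2/3}\jb{\mathsf z}^{l-1}dn\leq C_l$.
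\end{proof}

\subsection{Appendix B: local existence}

\begin{lemma}\label{local}
There is $\delta_2>0$ with the following property. Let $\theta_*\geq\frac12$ and $|u_*|\leq\theta_*$. Let the data satisfy \eqref{H1}, $E_0\in H^N$ and
\[
\big\|\theta_*^3F_0(x,u_*+\theta_*\xi)-[\mu,\mu]\big\|_{N,\ell}+\epsilon\theta_*^{-1}\|U_0\|_{H^N}\leq\delta_2.
\]
Then \eqref{VMB}, \eqref{Max} has a unique solution with the regularity \eqref{class} and $F_\pm\geq0$ on a time interval whose length depends only on $c$ and on upper bounds for $\theta_*$ and $\|E_0\|_{H^N}$.
\end{lemma}
\begin{proof}
Start from $F^0_\pm=\mathcal M_{u_*,\theta_*^2}$ and $E^0=B^0=0$. With the given data, solve
\[
\big\{\partial_t+v\cdot\nabla_x\pm(E^n+\epsilon v\times B^n)\cdot\nabla_v+\nu[F^n_++F^n_-]\big\}F^{n+1}_\pm=Q^+(F^n_\pm,F^n_++F^n_-).
\]
Let $[E^{n+1},B^{n+1}]$ solve the two evolution equations in \eqref{Max} with the current of $F^n$. The iterates are nonnegative. Use the variables $s=\theta_*t$ and $\xi=(v-u_*)/\theta_*$, and write $\theta_*^3F^n=\mu+g^n$. If $\mathcal T^n$ is the rescaled transport operator, then
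\begin{align*}
(\partial_s+\mathcal T^n_\pm+\nu)g^{n+1}_\pm&=K_\pm g^n+Q^+(g^n_\pm,g^n_++g^n_-)-\nu[g^n_++g^n_-]g^{n+1}_\pm\\
&\quad\pm\theta_*^{-2}(E^n+\epsilon u_*\times B^n)\cdot\xi\mu.
\end{align*}

Let $\mathcal A$ be the functional $\mathcal A_N$ of Proposition \ref{kin}, and let $\mathcal A^+$ be the same with the weight $\ell+\frac12$. Let $C_*$ denote constants depending on the quantities named in the statement. Suppose that
\begin{gather*}
\mathcal A(g^n)+\lambda\int_0^s\mathcal A^+(g^n)\leq4\delta_2^2,\\
\epsilon\theta_*^{-1}\|B^n\|_{H^N}\leq2\delta_2,\qquad\|[E^n,B^n]\|_{H^N}\leq\|[E_0,B_0]\|_{H^N}+1.
\end{gather*}
We estimate as in Step 1 of Proposition \ref{kin}. The terms containing $E^n$ lose no weight and are bounded by $C_*(1+\mathcal A(g^{n+1}))$. The magnetic commutators and the quadratic terms lose one weight, and they carry a factor $O(\delta_2)$. The term $Kg^n$ is treated by Lemma \ref{coll} (ii). For $\ell_0$ large, and $\kappa$ and then $\delta_2$ small, we get
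\[
\mathcal A(g^{n+1})'+\lambda\mathcal A^+(g^{n+1})\leq\tfrac\lambda2\mathcal A^+(g^n)+C_*\big(1+\mathcal A(g^n)+\mathcal A(g^{n+1})\big).
\]
The $H^N$ norms of $U^{n+1}$ and of $[E^{n+1},B^{n+1}]$ exceed their initial values by at most $C_*s$. So the three bounds propagate on a short interval independent of $n$.

The differences of successive iterates, measured in $H^0_{\ell-1}\times L^2$, satisfy the same inequality without the constant term. Here the factors which are not differences are estimated in $L^\infty_x$. The scheme is thus a contraction for short time. Its limit is a solution, and the divergence constraints are propagated. Each $\partial^\alpha_\beta g$ with $|\alpha|+|\beta|\leq N$ solves a transport equation with damping $\nu$ and source in $L^2_sH^0_{\ell-1/2}$. Hence it is continuous in $H^0_\ell$. Any other solution in the class \eqref{class} stays close to the Maxwellian for a short time, by continuity. The difference estimate then gives uniqueness.
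\end{proof}

\end{document}
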